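\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{alg}[thm]{Algorithm}
\newcommand{\E}{\mathrm{E}}
\newcommand{\Prob}{\mathrm{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\TT}{\mathcal{T}}
\allowdisplaybreaks

\title{Stochastic Runge-Kutta Methods of Order 1 in $L^p$-Norm\\
with Optimal Cost and Exactly Simulated Iterated Integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
R\"o{\ss}ler's two-stage stochastic Runge-Kutta methods converge with order $1$ in
$L^p$-norm, but their effective order drops to $2/3$ once the iterated stochastic
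integrals are paid for. We remove this loss. For It\^o equations in $\R^d$ driven by
$m$ Wiener processes, the convergence theorem is proved under weaker assumptions, and
a two-stage scheme is given whose error constant is independent of $d$ and $m$. This
scheme reaches error $\varepsilon$ with $\Oo(dm/\varepsilon)$ function values and random
variables on average. A matching lower bound holds jointly in $d$, $m$ and
$\varepsilon$. No commutativity or non-degeneracy is assumed. The main tool is exact
simulation. An explicit algorithm samples the increments and L\'evy areas of a Wiener
process of any dimension $m\ge2$ with $\Oo(m^3\log m)$ expected operations. More generally,
every finite family of iterated stochastic integrals can be sampled exactly in finite
expected time, so that every effective order is attainable for smooth coefficients.
\end{abstract}

\tableofcontents

\section{Introduction}

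The strong approximation of a $d$-dimensional stochastic differential equation (SDE)
with $m$ driving Wiener processes is cheap at order $1/2$. An Euler-Maruyama step takes
$\Oo(dm)$ scalar function values and $m$ Gaussian random variables. Order $1$ meets two
obstacles. The Milstein scheme \cite{KP} needs $d^2m$ derivatives. Moreover, for
non-commutative noise the increments alone do not suffice \cite{CC}, and twice iterated
stochastic integrals, or equivalently L\'evy areas, have to be supplied.

R\"o{\ss}ler removed the first obstacle by stochastic Runge-Kutta (SRK) methods with
$\Oo(dm)$ function values per step, using three stages in \cite{R10} and two in
\cite{R25}. His main theorem \cite[Theorem~3.1]{R25} gives conditions for order $1$ in
$L^p(\Omega)$, with an error constant that grows with $d$ and $m$. The second obstacle
remains there. The iterated integrals are approximated by the algorithm of Mrongowius and
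R\"o{\ss}ler \cite{MR}, a refinement of Wiktorsson's \cite{Wik}, which takes of order
$m^2+m^{3/2}h^{-1/2}$ random variables for a step of size $h$. Error $\varepsilon$
therefore costs of order $\varepsilon^{-3/2}$, that is, the effective order is $2/3$.
Finding better algorithms for these integrals is stated as an open problem in \cite{R25}.

For $m=2$ there are the nearly exact samplers of Gaines and Lyons \cite{GL} and of Malham
and Wiese \cite{MW}. For $m\ge3$ no exact sampler seems to be known, see \cite{Jel}.
Dela Cruz and Oberhauser \cite{DO} recently found the density of the area matrix, but
point out that this does not yield a joint sample with the increments. Coupling methods
avoid exact sampling. Davie \cite{D1,D2} obtained order $1$ in Wasserstein metrics under
non-degeneracy conditions, and also for degenerate equations by a coupling based on
truncated Fourier series, see the account in \cite{FL}. Flint and Lyons \cite{FL} obtained
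any order below $1-2/\gamma$ for $\mathrm{Lip}^\gamma$ vector fields with Gaussian
substitutes for the areas. Zhang \cite{Zh} studied couplings for triple integrals.
Finally, Blanchet, Jin and Liu \cite{BJL} sample the law of the solution itself exactly at
finite expected cost, provided the coefficients are bounded and uniformly elliptic.

The aim of this paper is to show that, in the cost model of \cite{R25}, order $1$ costs
no more per step than the Euler-Maruyama scheme, up to an absolute factor. We first
strengthen the convergence theorem of \cite{R25}. The Lipschitz condition on the Milstein
coefficients is dropped, less smoothness is needed, and a rescaled second stage makes the
error constant independent of the dimensions (Theorem~\ref{thm:conv}). We then simulate
the iterated integrals exactly (Theorems~\ref{thm:area} and~\ref{thm:all}). This gives
total cost $\Oo(dm/\varepsilon)$ (Theorem~\ref{thm:upper}), which is optimal
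(Theorem~\ref{thm:lower}). Exact simulation also turns every higher order of convergence
into an effective order, without ellipticity (Corollary~\ref{cor:all}).

Section~\ref{sec:setting} contains the assumptions. The methods, their convergence and
the samplers are presented in Section~\ref{sec:srk}, and their cost is determined in
Section~\ref{sec:cost}. Section~\ref{sec:disc} discusses the design and its limits. All
longer proofs are collected in Section~\ref{sec:proofs}.

\section{Setting and Assumptions}\label{sec:setting}

Let $W$ be an $m$-dimensional Wiener process with respect to a filtration
$(\mathcal F_t)$ satisfying the usual conditions. On $[t_0,T]$ we consider the It\^o SDE
\begin{equation}\label{sde}
X_t=X_{t_0}+\int_{t_0}^t a(u,X_u)\dd u+\int_{t_0}^t b(u,X_u)\dd W_u ,
\end{equation}
where $a$ has values in $\R^d$ and $b$ is a $d\times m$ matrix with columns $b^k$ and
entries $b^{i,k}$. We write $|\cdot|$ for the Euclidean or Frobenius norm, $\|\cdot\|_q$
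for the norm of $L^q(\Omega)$, and $f'$ for the derivative of $f(t,x)$ in $x$.

We assume that there is a constant $L$ such that, for $f\in\{a,b\}$ and all arguments,
\begin{gather}
|f(t,0)|\le L,\qquad |f'(t,x)v|\le L|v|,\qquad
|f'(t,x)v-f'(t,y)v|\le L\,|x-y|\,|v|, \tag{A1}\\
|f(t,x)-f(u,x)|\le L\,(1+|x|)\,|t-u|. \tag{A2}
\end{gather}
Only for methods that evaluate $b$ at different times within one step we also assume that
\begin{equation}
\partial_t b\ \text{ exists, and (A2) holds for }\
f=\partial_tb,\ \partial_{x_1}b,\dots,\partial_{x_d}b. \tag{A3}
\end{equation}
The assumptions of \cite[Theorem~3.1]{R25} imply (A1)--(A3). They also demand that all
products $(b^k)'b^l$ be globally Lipschitz continuous. This excludes, for example,
$b(x)=x+\sin x$, which is admitted here.

\section{Stochastic Runge-Kutta Methods}\label{sec:srk}

Let $t_0<\dots<t_N=T$ be any grid, $h_n=t_{n+1}-t_n$ and $h=\max_nh_n$. Put
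\[
\Delta W_n=W_{t_{n+1}}-W_{t_n},\qquad
I_n=(I_{(l,k),n})_{l,k}=\int_{t_n}^{t_{n+1}}(W_u-W_{t_n})\dd W_u^T .
\]

\subsection{The Methods and Their Convergence}

The $s$-stage method of \cite{R25} is given by $Y_0=X_{t_0}$ and
\begin{equation}\label{srk}
\begin{aligned}
Y_{n+1}&=Y_n+h_n\sum_{i}\alpha_i\,\mathsf a_i
 +\sum_{i,k}\big(\beta_i^{(1)}\Delta W_n^k+\beta_i^{(2)}\big)\,\mathsf b_i^k,\\
H_i^{(0)}&=Y_n+h_n\sum_jA^{(0)}_{i,j}\,\mathsf a_j,\\
H_i^{(k)}&=Y_n+h_n\sum_jA^{(1)}_{i,j}\,\mathsf a_j
 +\sum_{j<i}\sum_l B^{(1)}_{i,j}\,\mathsf b_j^l\,I_{(l,k),n},
\end{aligned}
\end{equation}
where $\mathsf a_i=a(t_n+c_i^{(0)}h_n,H_i^{(0)})$ and
$\mathsf b_i^k=b^k(t_n+c_i^{(1)}h_n,H_i^{(k)})$. Here $1\le i,j\le s$ and $1\le k,l\le m$,
the nodes lie in $[0,1]$, and $B^{(1)}$ is strictly lower triangular. Drift-implicit
schemes are allowed. With $e=(1,\dots,1)^T$, R\"o{\ss}ler's order conditions are
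\begin{gather}
\alpha^Te={\beta^{(1)}}^Te=1,\qquad
{\beta^{(2)}}^Te={\beta^{(2)}}^Tc^{(1)}={\beta^{(2)}}^TA^{(1)}e=0,\label{oc1}\\
{\beta^{(2)}}^TB^{(1)}e=1.\label{oc2}
\end{gather}
We also consider the two-stage scheme
\begin{equation}\label{two}
\begin{aligned}
Y_{n+1}&=Y_n+a(t_n,Y_n)h_n+b(t_n,Y_n)\Delta W_n
 +\frac1{\theta_n}\sum_k\big(b^k(t_n,H^{(k)})-b^k(t_n,Y_n)\big),\\
H^{(k)}&=Y_n+\theta_n\sum_l b^l(t_n,Y_n)\,I_{(l,k),n},\qquad
\theta_n=\frac1{m(1+|Y_n|)} .
\end{aligned}
\end{equation}
With $\theta_n=1$ this would be the scheme SRI2s1 of \cite{R25}.

\begin{thm}\label{thm:conv}
Let $p\ge2$ and $X_{t_0}\in L^{2p}(\Omega)$, and assume \textup{(A1)} and \textup{(A2)}.
Then
\begin{equation}\label{err}
\Big\|\max_{0\le n\le N}|X_{t_n}-Y_n|\Big\|_p\le C\,(1+\|X_{t_0}\|_{2p})^2\,h^{\gamma}
\end{equation}
holds, with $C$ independent of the grid, in the following cases.
\begin{enumerate}[i)]
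\item For method \eqref{srk} and all sufficiently small $h$, with $\gamma=1/2$ under
\eqref{oc1} and with $\gamma=1$ under \eqref{oc1} and \eqref{oc2}. Here \textup{(A3)} is
assumed if the nodes $c_i^{(1)}$ are not all equal.
\item For scheme \eqref{two} and every grid, with $\gamma=1$ and with $C$ depending only
on $p$, $L$ and $T-t_0$. In particular, $C$ does not depend on $d$ or $m$.
\end{enumerate}
\end{thm}

The proof is given in Section~\ref{sec:pconv}. Part i) contains \cite[Theorem~3.1]{R25}.
For $s=2$ the conditions \eqref{oc1} and \eqref{oc2} force $c_1^{(1)}=c_2^{(1)}$, so no
two-stage scheme of order $1$ needs (A3).

\subsection{Exact Simulation of Twice Iterated Integrals}

Algorithms work with real numbers and may draw standard Gaussian and uniform random
variables. An \emph{operation} is such a draw, an arithmetic operation, a comparison, or
an evaluation of $\sqrt{\cdot}$, $\exp$ or $\log$. By scaling it suffices to sample
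$(W_1,\int_0^1W\dd W^T)$.

Let $n_j=2^{j+1}m$ for $j\ge0$. For an $m$-dimensional Wiener process $V$ on $[0,1]$ and
$n=n_j$, put $v_i=\frac12(V_{(i-1)/n}+V_{i/n})$, $w_i=V_{i/n}-V_{(i-1)/n}$ and
\begin{equation}\label{PS}
P_j=\frac1n\sum_{i=1}^nv_iv_i^T,\qquad S_j=\sum_{i=1}^nw_iw_i^T .
\end{equation}
The vector $(v_1,\dots,v_n)$ has a density and $n\ge m$, so $P_j$ is a.s.\ positive
definite. Let $P_j=F_jF_j^T$ be its Cholesky factorization.

A \emph{$j$-pair} $(Z,R)$ consists of an $m\times m$ matrix $Z$ of independent standard
Gaussian entries and an independent $m\times m$ Wishart matrix $R$ with identity scale
and $n_j-m$ degrees of freedom. Its \emph{size} $\chi=|Z|^2+\tr R$ is chi-square
distributed with $mn_j$ degrees of freedom. We shall see that, with independent $j$-pairs
$(Z_j,R_j)$,
\begin{equation}\label{rec}
S_{j+1}=\frac{S_j}2+\frac{Z_jZ_j^T+R_j}{2n_j},\qquad
P_{j+1}=P_j+\frac{F_jZ_j^T+Z_jF_j^T}{4n_j}+\frac{S_{j+1}}{8n_j}.
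\end{equation}

\begin{alg}\label{alg}\mbox{}
\begin{enumerate}
\item Simulate $V$ at the times $i/n_0$ and compute $P_0$ and $S_0$. Draw $K\ge0$ with
$\Prob(K=k)=2^{-k-1}$. Mark level $K-1$ if $K\ge1$. Mark each level $j<K-1$ independently
with probability $q_j=1/(2^{j+2}-1)$. No other level is marked.
\item Whenever $(P_{j+1},S_{j+1})$ is needed for the first time, compute it by \eqref{rec}
and store it, choosing $(Z_j,R_j)$ as follows. If $j$ is marked, draw a $j$-pair $(Z,R)$,
and if its size satisfies $\chi>2mn_j$, take $(Z_j,R_j)=(\sqrt2Z,2R)$ with probability
$2^{mn_j/2}\exp(-\chi/2)/q_j$. In all other cases draw new $j$-pairs until one has size at
most $4mn_j$, and take that one.
\item Put $\sigma=\max\{\tr S_K,4m\}$ and $\eta_j=2(\sigma\tr(P_j^{-1})/n_j)^{1/2}$. Find
the first $j_*\ge K$ with $\eta_{j_*}\le1/(4m^2)$.
\item Draw a standard Gaussian $m\times m$ matrix $\Gamma$ and a standard exponential
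variable $\mathcal E$. Put $G=(1+\eta_{j_*})F_{j_*}\Gamma$ and
$\tau=|\Gamma|^2+2\mathcal E$. For $j=j_*,j_*+1,\dots$ compute $Q_j=|F_j^{-1}G|^2$. If
$Q_j\le(1-\eta_j)^2\tau$, go to step 5. If $Q_j>(1+\eta_j)^2\tau$, restart step 4.
\item Return $V_1$ and $\frac12(V_1V_1^T-\Id+G-G^T)$.
\end{enumerate}
\end{alg}

\begin{thm}\label{thm:area}
For every $m\ge1$, Algorithm~\ref{alg} terminates a.s., and its output has exactly the law
of $(W_1,\int_0^1W\dd W^T)$. On average it uses at most $Cm^2\log(2m)$ random variables
and $Cm^3\log(2m)$ operations, where $C$ is an absolute constant.
\end{thm}

For the proof see Section~\ref{sec:parea}.

\subsection{Exact Simulation of Arbitrary Iterated Integrals}

For $\ell,\ell_0\ge1$ let $\mathcal A$ be the set of words over $\{0,1,\dots,m\}$, the
empty word included, with at most $\ell$ nonzero letters and at most $\ell_0$ zeros. For a
word $\omega$ let $J_\omega$ be the corresponding iterated Stratonovich integral over
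$[0,1]$, where $W^0_t=t$.

\begin{thm}\label{thm:all}
For all $m,\ell,\ell_0\ge1$ there exists an algorithm whose output has exactly the law of
$(J_\omega)_{\omega\in\mathcal A}$, which uses at most $2|\mathcal A|$ random variables on
average, and whose expected number of operations is finite.
\end{thm}

The proof is in Section~\ref{sec:pall}. Unlike Theorem~\ref{thm:area}, this is an
existence result. The algorithm contains finitely many rational constants, depending on
$(m,\ell,\ell_0)$, which we do not compute.

\section{Computational Cost}\label{sec:cost}

\subsection{The Cost Model and an Upper Bound}

We use the model of \cite[Section~4.1]{R25}. One unit is charged for each value of an
entry of $a$ or $b$, or of a partial derivative of such an entry, and for each scalar
random variable. A uniform variable can be computed from two Gaussian ones, so admitting
it changes the cost by at most a factor $2$. Arithmetic is free in this model, and we
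report it separately.

A scheme is \emph{simulated exactly} if the output has the law of
$(W_{t_n}-W_{t_0},Y_n)_{n\le N}$. On an extended probability space the output is then the
scheme driven by some Wiener process, and \eqref{err} applies to it.

\begin{thm}\label{thm:upper}
For all $d,m\ge1$ and every grid, scheme \eqref{two} can be simulated exactly at expected
cost at most $21\,dm$ per step. The expected number of operations per step is bounded in
terms of $d$ and $m$ only. Hence, under the assumptions of Theorem~\ref{thm:conv}, the
error in \eqref{err} can be made at most $\varepsilon\in(0,1]$ at expected cost
\[
C\,\frac{dm}{\varepsilon},
\]
where $C$ depends only on $p$, $L$, $T-t_0$ and $\|X_{t_0}\|_{2p}$. If Algorithm~\ref{alg}
is used instead, a step has expected cost $\Oo(dm+m^2\log(2m))$ and takes
$\Oo(dm^2+m^3\log(2m))$ operations on average.
\end{thm}

The proof is in Section~\ref{sec:pupper}. Table~\ref{tab} compares the costs.

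\begin{table}[htbp]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|c|c|c|}
\hline
Scheme & Order & Cost per step & Effective order\\ \hline
Euler-Maruyama & $1/2$ & $d+dm+m$ & $1/2$\\
SRI2s1 as in \cite{R25} & $1$ & $\Oo(dm+m^2+m^{3/2}h^{-1/2})$ & $2/3$\\
\eqref{two} with Algorithm~\ref{alg} & $1$ & $\Oo(dm+m^2\log(2m))$ & $1$\\
\eqref{two} with Theorem~\ref{thm:all} & $1$ & at most $21\,dm$ & $1$\\ \hline
\end{tabular}
\caption{Expected cost for non-commutative noise. Effective order $\gamma$ means that
error $\varepsilon$ is reached at cost $\Oo(\varepsilon^{-1/\gamma})$.}\label{tab}
\end{table}

\begin{cor}\label{cor:all}
Suppose that a scheme converges with order $\gamma>0$ and that each step uses a fixed
finite family of iterated It\^o or Stratonovich integrals and a bounded number of function
values and operations. Then it can be simulated exactly, and error $\varepsilon$ is
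reached at expected cost $\Oo(\varepsilon^{-1/\gamma})$, even if all operations are counted.
\end{cor}

\begin{proof}
Iterated It\^o integrals are linear combinations of iterated Stratonovich integrals of no
greater length. Apply Theorem~\ref{thm:all} and Brownian scaling in each step.
\end{proof}

This covers the Stratonovich methods of \cite{R25}. It also covers the It\^o-Taylor
schemes, which reach every order $\gamma\in\frac12\mathbb N$ in $L^2(\Omega)$ for
coefficients that are smooth and bounded together with all their derivatives
\cite[Theorem~10.6.3]{KP}.

\subsection{A Matching Lower Bound}

Let $\mathcal K_{d,m}$ be the class of SDEs \eqref{sde} on $[0,1]$ with $X_0=0$ that
satisfy (A1) and (A2) with $L=2$. A \emph{strong approximation method} sees the whole
path of $W$ and any independent random numbers free of charge. It adaptively evaluates
entries of $a$ and $b$ or their partial derivatives, stops, and returns a measurable
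function $\widehat X$ of what it has seen.

\begin{thm}\label{thm:lower}
There are absolute constants $c,\varepsilon_0>0$ with the following property. Let $d\ge4$,
$m\ge3$ and $0<\varepsilon\le\varepsilon_0$. Every strong approximation method with
$\|X_1-\widehat X\|_2\le\varepsilon$ throughout $\mathcal K_{d,m}$ makes at least
$c\,dm/\varepsilon$ evaluations on average for some SDE in $\mathcal K_{d,m}$.
\end{thm}

The proof, in Section~\ref{sec:plower}, uses only autonomous equations whose coefficients
are smooth and bounded with all their derivatives. These also satisfy the assumptions of
\cite{R25}. Thus the cost in Theorem~\ref{thm:upper} is optimal on $\mathcal K_{d,m}$, up
to a factor depending only on $p$.

\section{Discussion of the Design}\label{sec:disc}

The factor $\theta_n$ in \eqref{two} prevents the $m$ Taylor remainders from adding up.
For $d=1$, $a=0$ and $b^k(x)=m^{-1/2}\sin x$, the assumptions hold with $L=1$ and the
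solution is a martingale. Yet a step from $y$ with $\theta_n=1$ has mean
$y-\frac14\sqrt m\,h^2\sin^3y+\Oo(h^3)$. The dependence of $\theta_n$ on $|Y_n|$ keeps the
remainder of linear growth, which is needed for moment bounds that are uniform in $m$.

Algorithm~\ref{alg} starts from the classical fact, also used in \cite{Wik}, that the
L\'evy area is a Gaussian variance mixture. The random covariance is $\int_0^1VV^T\dd t$.
The new ingredient is recursion \eqref{rec}, which doubles the resolution of this integral
at a cost that does not grow with the resolution. Deciding a rejection test from
converging bounds is the idea of the series method \cite{Dev} and of $\varepsilon$-strong
simulation \cite{BPR}. Drawing the last exceptional level in advance follows the
record-breaker technique of \cite{BCD}.

Theorem~\ref{thm:all} combines the series method with the recombination of Litterer and
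Lyons \cite{LL} and with the invariance of the target law under concatenation and
rescaling. This invariance was used for L\'evy areas in \cite{Jel}. The comparison with an
interpolated Milstein step in Section~\ref{sec:pconv} is a standard device, cf.\ \cite{Pag}.
The lower bound uses Bakhvalov's averaging over random signs \cite{Nov}. For lower bounds
for scalar SDEs in a related information model see \cite{MP}.

Three limits should be noted. First, the bound $21\,dm$ relies on the sampler of
Theorem~\ref{thm:all}, whose arithmetic is far too expensive for practical use.
Algorithm~\ref{alg} is the one meant for computation, although we report no experiments.
We do not obtain cost $\Oo(dm)$ for all $d,m$ together with polynomially many operations.
Second, the samplers generate the noise. They do not recover the areas of a prescribed
path. Third, Theorem~\ref{thm:lower} concerns the solution driven by a given $W$. It does
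not apply to algorithms that only reproduce the law of $X$, such as those of \cite{BJL}.

\section{Appendix. Proofs}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:conv}}\label{sec:pconv}

The constants in Burkholder's inequalities for Hilbert space valued martingales do not
depend on the dimension. In case ii), all constants below therefore depend only on $L$,
$T-t_0$ and the moment exponent. In case i) they may also depend on $d$, $m$ and the
coefficients of the method.

Let $\Phi_n(y)$ be the result of one step from a deterministic point $y$ at time $t_n$.
Put $\lambda=1+|y|$ and $\tau_i=t_n+c_i^{(1)}h_n$, with $\tau_1=t_n$ for scheme
\eqref{two}. For $f\in\{a,b\}$ let $f_n$ and $f_n'$ be the values of $f$ and $f'$ at
$(\tau_1,y)$. For $u\in[t_n,t_{n+1})$ put $\xi_u=b_n(W_u-W_{t_n})$, and let
\[
\Delta^k=\int_{t_n}^{t_{n+1}}\xi_u\dd W_u^k=\sum_lb_n^lI_{(l,k),n},\qquad
M_n=\int_{t_n}^{t_{n+1}}(b_n'\xi_u)\dd W_u=\sum_k(b_n^k)'\Delta^k .
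\]
In this subsection $O(x)$ denotes a random vector whose $L^q$-norm is at most $C_qx$ for
every $q<\infty$. By Burkholder's inequality, $\Delta^k$ and $M_n$ are $O(\lambda h_n)$.

\begin{lem}\label{lem:local}
In each case of Theorem~\ref{thm:conv},
\begin{align}
\Phi_n(y)&=y+b_n\Delta W_n+O(\lambda h_n),\label{loc1}\\
\Phi_n(y)&=y+a_nh_n+b_n\Delta W_n+M_n+R_n,\qquad R_n=U_n+O(\lambda^2h_n^2),\label{loc2}
\end{align}
where $\E U_n=0$ and $U_n=O(\lambda h_n^{\gamma+1/2})$.
\end{lem}

\begin{proof}
For scheme \eqref{two}, Taylor's formula and (A1) give
\[
|R_n|\le\frac{L\theta_n}{2}\sum_k|\Delta^k|^2
=\frac{L}{2\lambda}\cdot\frac1m\sum_k|\Delta^k|^2=O(\lambda h_n^2).
\]
This proves both claims with $U_n=0$.

Now consider \eqref{srk}. For small $h$ the drift stages are uniquely determined by a
contraction, and $|H_i^{(0)}-y|\le C\lambda h_n$. Induction on $i$, linear growth and
H\"older's inequality give $H_i^{(k)}-y=O(\lambda h_n)$. Thus
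$\mathsf a_i=a_n+O(\lambda h_n)$ and $\mathsf b_i^k=b_n^k+O(\lambda h_n)$, and
\eqref{loc1} follows from \eqref{oc1}. Inserting these estimates in the stages yields
\[
H_i^{(k)}-y=(A^{(1)}e)_i\,a_nh_n+(B^{(1)}e)_i\,\Delta^k+O(\lambda h_n^2).
\]
By Taylor's formula, and by (A3) if $\tau_i\ne\tau_1$,
\begin{equation}\label{bexp}
\mathsf b_i^k=b^k(\tau_i,y)+(b_n^k)'\big[(A^{(1)}e)_i\,a_nh_n+(B^{(1)}e)_i\,\Delta^k\big]
+O(\lambda^2h_n^2).
\end{equation}
The sum $\sum_i\beta_i^{(2)}b^k(\tau_i,y)$ vanishes if the nodes are equal. Otherwise it
is $O(\lambda h_n^2)$ by (A3) and \eqref{oc1}. Hence
\[
\sum_{i,k}\beta_i^{(2)}\mathsf b_i^k=\big({\beta^{(2)}}^TB^{(1)}e\big)M_n+O(\lambda^2h_n^2).
\]
Also by \eqref{bexp},
$\sum_{i,k}\beta_i^{(1)}\Delta W_n^k\,\mathsf b_i^k=b_n\Delta W_n+\widetilde U_n+O(\lambda^2h_n^2)$.
Here $\widetilde U_n$ is a linear combination of the variables $h_n\Delta W_n^k$ and
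$\Delta W_n^kI_{(l,k),n}$ with deterministic coefficients of size at most $C\lambda$.
These variables change sign when $W$ is replaced by $-W$. So $\E\widetilde U_n=0$, and
$\widetilde U_n=O(\lambda h_n^{3/2})$. The drift contributes $a_nh_n+O(\lambda h_n^2)$.
Thus \eqref{loc2} holds with $U_n=\widetilde U_n+({\beta^{(2)}}^TB^{(1)}e-1)M_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
From now on $y=Y_n$, and the estimates above hold conditionally on $\mathcal F_{t_n}$.
Let $u_n=1+\|Y_n\|_{2p}$ and $\Lambda=u_0^2$. Summing \eqref{loc1} and applying the
inequalities of Minkowski and Burkholder gives
\[
u_n\le u_0+C\sum_{l<n}h_lu_l+C\Big(\sum_{l<n}h_lu_l^2\Big)^{1/2}.
\]
After squaring, the discrete Gronwall lemma yields $u_n^2\le C\Lambda$. By \eqref{loc2}
and Burkholder's inequality it follows that
\begin{equation}\label{sumR}
\Big\|\max_n\Big|\sum_{l<n}R_l\Big|\Big\|_p
\le C\Lambda\Big(\sum_lh_l^{2\gamma+1}\Big)^{1/2}+C\Lambda\sum_lh_l^2\le C\Lambda h^\gamma .
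\end{equation}
Put $\bar Y_T=Y_N$ and, for $t\in[t_n,t_{n+1})$,
\[
\bar Y_t=Y_n+a_n(t-t_n)+\int_{t_n}^t(b_n+b_n'\xi_u)\dd W_u .
\]
Then $\bar Y_t-Y_n=\xi_t+O(\lambda h_n)$ and $\xi_t=O(\lambda h_n^{1/2})$. For
$f\in\{a,b\}$, (A1) and (A2) therefore give
\[
f(t,\bar Y_t)=f_n+f_n'\xi_t+r_t^f,\qquad \|r_t^f\|_p\le C\Lambda h .
\]
Consequently
$\bar Y_t=X_{t_0}+\int_{t_0}^ta(u,\bar Y_u)\dd u+\int_{t_0}^tb(u,\bar Y_u)\dd W_u+\Xi_t$,
where
\[
\Xi_t=\sum_{n:\,t_{n+1}\le t}R_n-\int_{t_0}^tr_u^a\dd u-\int_{t_0}^tr_u^b\dd W_u
-\sum_{n:\,t_n<t}\int_{t_n}^{\min\{t,t_{n+1}\}}a_n'\xi_u\dd u .
\]
The terms of the last sum are martingale differences with $L^p$-norm at most
$C\Lambda h_n^{3/2}$. With \eqref{sumR} and Burkholder's inequality we obtain
\[
\sup_t\|\Xi_t\|_p+\big\|\max_n|\Xi_{t_n}|\big\|_p\le C\Lambda h^\gamma .
\]
Subtracting the equations for $X$ and $\bar Y$ and using the Lipschitz continuity of $a$
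and $b$ gives
\[
\|X_t-\bar Y_t\|_p^2\le C\Lambda^2h^{2\gamma}+C\int_{t_0}^t\|X_u-\bar Y_u\|_p^2\dd u .
\]
The same right-hand side, with $t=T$, bounds $\|\max_n|X_{t_n}-Y_n|\|_p^2$. Gronwall's
lemma completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:area}}\label{sec:parea}

We write $x\wedge y=xy^T-yx^T$ and $|x|_P=(x^TPx)^{1/2}$, and use $\preceq$ for the order
of symmetric matrices. Let $\Sigma=\int_0^1V_tV_t^T\dd t$.

\begin{lem}\label{lem:dec}
Given $V$, let the $m$ columns of $G$ be independent with law $\mathcal N(0,\Sigma)$. Then
$(V_1,\frac12(V_1V_1^T-\Id+G-G^T))$ has the law of $(W_1,\int_0^1W\dd W^T)$.
\end{lem}

\begin{proof}
We may take $G=\int_0^1V\dd U^T$ with a Wiener process $U$ independent of $V$. The
processes $V^\pm=\frac12(V\pm U)$ are independent and have covariance $\frac t2\Id$. Hence
$W_0=0$ and
\[
W_{(1+t)/2}-W_{1/2}=V_t^+,\qquad W_{1/2}-W_{(1-t)/2}=V_t^-,\qquad 0\le t\le1,
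\]
define a Wiener process with $W_1=V_1$. Reversing time changes the sign of the L\'evy
area, as one sees from polygonal approximations. Splitting at time $1/2$ thus gives
\begin{align*}
\int_0^1W\wedge\dd W&=\int_0^1V^+\wedge\dd V^+-\int_0^1V^-\wedge\dd V^-+V_1^-\wedge V_1^+\\
&=\frac12\Big(\int_0^1V\wedge\dd U+\int_0^1U\wedge\dd V+V_1\wedge U_1\Big)
=\int_0^1V\wedge\dd U=G-G^T,
\end{align*}
where we integrated by parts. By It\^o's formula the symmetric part of $\int_0^1W\dd W^T$
is $\frac12(W_1W_1^T-\Id)$.
\end{proof}

\begin{lem}\label{lem:rec}
The matrices \eqref{PS} satisfy \eqref{rec}, where the $(Z_j,R_j)$ are $j$-pairs that are
independent of each other and of $(V_{i/n_0})_i$. Moreover, a.s.\ $P_j\to\Sigma$ and
\begin{equation}\label{step}
\big||x|_{P_{j+1}}-|x|_{P_j}\big|\le\Big(\frac{\tr S_{j+1}}{8n_j}\Big)^{1/2}|x|
\qquad\text{for all }x\in\R^m .
\end{equation}
\end{lem}

\begin{proof}
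Let $n=n_j$. The value of $V$ at the midpoint of the $i$-th interval is $v_i+z_i$, where
$\zeta=2\sqrt n\,(z_1,\dots,z_n)$ is a standard Gaussian $m\times n$ matrix independent of
$(V_{i/n})_i$. On the two halves of this interval, $v_i$ is replaced by
$v_i+z_i/2\mp w_i/4$ and $w_i$ by $w_i/2\pm z_i$. Therefore
\[
S_{j+1}=\frac{S_j}2+\frac{\zeta\zeta^T}{2n},\qquad
P_{j+1}=P_j+\frac1{2n}\sum_i(v_iz_i^T+z_iv_i^T)+\frac{S_{j+1}}{8n}.
\]
The matrix $\Theta=n^{-1/2}F_j^{-1}(v_1,\dots,v_n)$ has orthonormal rows. Put
$Z_j=\zeta\Theta^T$ and $R_j=\zeta(\Id-\Theta^T\Theta)\zeta^T$. By rotation invariance,
$(Z_j,R_j)$ is a $j$-pair conditionally on $(V_{i/n})_i$, which proves the independence.
Since $\zeta\zeta^T=Z_jZ_j^T+R_j$ and $\sum_iv_iz_i^T=\frac12F_jZ_j^T$, we get \eqref{rec}.

Let $V^{(j)}$ be the step function with the values $v_i$. It converges uniformly to $V$,
and $|x|_{P_j}$ is the norm of $x^TV^{(j)}$ in $L^2[0,1]$. The squared norm of
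$x^T(V^{(j+1)}-V^{(j)})$ is
\[
\frac1n\sum_i\Big(\frac{(x^Tz_i)^2}4+\frac{(x^Tw_i)^2}{16}\Big)=\frac{x^TS_{j+1}x}{8n}.
\]
So \eqref{step} follows from the triangle inequality.
\end{proof}

\begin{lem}\label{lem:marks}
If step 2 of Algorithm~\ref{alg} is carried out for all $j$, it produces $j$-pairs that are
independent of each other and of $(V_{i/n_0})_i$. For $j\ge K$ their size is at most $4mn_j$.
\end{lem}

\begin{proof}
Since $1-q_j=(1-2^{-j-1})/(1-2^{-j-2})$, we have
$\prod_{j\ge k}(1-q_j)=1-2^{-k-1}=\Prob(K\le k)$. Thus step 1 is equivalent to marking all
levels independently with probabilities $q_j$, where $K$ is the least $k$ such that no
level $j\ge k$ is marked.

Put $\nu=mn_j$. A $j$-pair is a function of $\nu$ standard Gaussian variables, and
$(\sqrt2Z,2R)$ is the same function of these variables multiplied by $\sqrt2$. Hence the
law of $(Z,R)$ has density $2^{\nu/2}\exp(-\chi'/4)$ with respect to the law of
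$(\sqrt2Z,2R)$, where $\chi'$ is the size of the argument. In step 2 we have $\chi'=2\chi$.
For $\chi'>4\nu$ the density is at most $(2\exp(-2))^{\nu/2}\le3^{-2^j}\le q_j$, so the
probability in step 2 is at most $1$. Averaged over the mark, the first alternative in
step 2 therefore produces the law of a $j$-pair restricted to sizes above $4\nu$. The
second alternative occurs with the complementary probability and produces the law
conditioned on size at most $4\nu$. For $j\ge K$ only the second alternative is possible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:area}]
Imagine that all levels are generated, and let $\mathcal G$ be the $\sigma$-algebra of
steps 1 and 2. By Lemmas~\ref{lem:rec} and~\ref{lem:marks}, $(V_1,(P_j,S_j)_j)$ has the
same law as for a complete Wiener path. In particular \eqref{step} holds,
$\Sigma=P_\infty=\lim P_j$ exists, and $(V_1,\Sigma)$ has the law required in
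Lemma~\ref{lem:dec}.

\emph{Bounds for $\Sigma$.} For $j\ge K$ we have $\tr S_{j+1}\le\frac12\tr S_j+2m$, so
$\tr S_j\le\sigma$. Summing \eqref{step} gives, for $K\le j<i\le\infty$,
\begin{equation}\label{bracket}
\big||x|_{P_i}-|x|_{P_j}\big|\le2(\sigma/n_j)^{1/2}|x|\le\eta_j|x|_{P_j}.
\end{equation}

\emph{The level $j_*$.} The Karhunen-Lo\`eve expansion gives
$\Sigma=\sum_{k\ge1}((k-\frac12)\pi)^{-2}g_kg_k^T$ with independent standard Gaussian
vectors $g_k$. The inverse of the Wishart matrix $\sum_{k\le m+2}g_kg_k^T$ has mean $\Id$
\cite[Section~3.2]{Mui}. Hence $\E\tr\Sigma^{-1}\le\pi^2m(m+2)^2$. Suppose that $j\ge K$
and $n_j\ge256\,m^4\sigma\tr\Sigma^{-1}$. Then the middle term of \eqref{bracket} is at
most $|x|_\Sigma/8$. So $P_j\succeq\Sigma/4$, and hence $\eta_j\le1/(4m^2)$. Therefore
\[
j_*\le K+\log_2\big(1+256\,m^4\sigma\tr\Sigma^{-1}\big).
\]
Further, $\sigma\le2^K(4m+\sum_j2^{-j}\tr S_j)$, and the bracket has mean $6m$. Since
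$\E K=1$, Jensen's inequality applied to each factor gives $\E j_*\le C\log(2m)$.

\emph{Exactness.} Write $\eta=\eta_{j_*}$ and $\Pi=(1+\eta)^2P_{j_*}$. By \eqref{bracket},
\begin{equation}\label{sand}
(1-\eta)^2P_{j_*}\preceq P_j\preceq\Pi\quad(j_*\le j\le\infty),\qquad\text{so}\qquad
\eta_j\le\frac{2^{-(j-j_*)/2}}{3m^2}\quad(j\ge j_*).
\end{equation}
Let $Q=\tr(G^T\Sigma^{-1}G)$. Again by \eqref{bracket},
$(1+\eta_j)^{-2}Q_j\le Q\le(1-\eta_j)^{-2}Q_j$. So a trial in step 4, if it ends, accepts
precisely when $Q\le\tau$. We show below that it ends a.s.

Given $\mathcal G$, the columns of the proposal $G$ are independent with law
$\mathcal N(0,\Pi)$, and $|\Gamma|^2=\tr(G^T\Pi^{-1}G)\le Q$. Thus $G$ is accepted with
probability $\exp(-\frac12(Q-|\Gamma|^2))$. The accepted matrix has conditional density
proportional to $\exp(-Q/2)$, so its columns are independent with law
$\mathcal N(0,\Sigma)$. By Lemma~\ref{lem:dec} the output is exact.

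\emph{Cost.} Given $\mathcal G$, the trials are independent and identically distributed.
Each succeeds with probability
\[
\Big(\frac{\det\Sigma}{\det\Pi}\Big)^{m/2}\ge\Big(\frac{1-\eta}{1+\eta}\Big)^{m^2}
\ge1-2\eta m^2\ge\frac12 .
\]
The test at level $j$ is inconclusive only if $\tau$ lies between $(1+\eta_j)^{-2}Q_j$ and
$(1-\eta_j)^{-2}Q_j$. By \eqref{sand} this interval has length at most
$6\eta_jQ_j\le18\eta_j|\Gamma|^2$. Given $\mathcal G$ and $\Gamma$, the density of $\tau$
is at most $1/2$. So, given $\mathcal G$, the test is inconclusive with probability at most
$9m^2\eta_j\le3\cdot2^{-(j-j_*)/2}$. Hence every trial ends a.s., and by Wald's identity
the expected total number of tests is bounded by an absolute constant. The expected number
of levels that are actually generated is therefore at most $C\log(2m)$.

By Bartlett's decomposition \cite[Section~3.2]{Mui}, the matrix $R$ of a $j$-pair is the
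product of a lower triangular matrix and its transpose. This triangular matrix has
independent entries, which are standard Gaussian below the diagonal and square roots of
chi-square variables on it. A chi-square variable can be generated exactly in expected
time bounded uniformly in its degrees of freedom \cite[Section~IX.3]{Dev}. By Markov's
inequality a $j$-pair has size at most $4mn_j$ with probability at least $3/4$. So, given
everything generated before, a new level needs $\Oo(m^2)$ random variables and $\Oo(m^3)$
operations on average. The same bounds hold for step 1, for each proposal and for each test.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:all}}\label{sec:pall}

Constants in this subsection may depend on $m$, $\ell$ and $\ell_0$. Consider the algebra
with basis $\mathcal A$ in which words are concatenated and words outside $\mathcal A$ are
set to zero. Let $\mathfrak g$ be the nilpotent Lie algebra generated by the letters
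$e_0,\dots,e_m$. The polynomial product $xy=\log(\exp x\exp y)$ makes $\mathfrak g$ a
group, with Lebesgue measure as Haar measure. Give $e_0$ weight $2$ and the other letters
weight $1$. Let $\delta_\lambda$ be the automorphism that multiplies elements of weight
$w$ by $\lambda^w$. Put
$\mathfrak h=\operatorname{span}\{e_1,\dots,e_m\}+[\mathfrak g,\mathfrak g]$, and identify
it with $\R^D$ by a homogeneous basis extending $e_1,\dots,e_m$. Then $D+2\le|\mathcal A|$.
Coordinates, monomials, moments and partial derivatives inherit weights.

By the Chen-Strichartz formula \cite[Chapter~1]{Bau}, the iterated Stratonovich integrals
over $[0,t]$ are the coefficients of $\exp g_t$, where $g_t\in te_0+\mathfrak h$. The
process $g$ solves $\mathrm dg=\mathcal V_0(g)\dd t+\sum_k\mathcal V_k(g)\circ\mathrm dW^k$,
with $\mathcal V_k$ the left-invariant vector field of $e_k$. It has moments of all orders
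and independent stationary increments in the group, and $g_{\lambda^2t}$ has the law of
$\delta_\lambda g_t$. We identify $z\in\mathfrak h$ with $e_0+z$. It suffices to sample
the law $\mu$ of $g_1$ on $\R^D$.

\begin{lem}\label{lem:schwartz}
The law $\mu$ has a density $\varphi$ in the Schwartz class.
\end{lem}

\begin{proof}
By It\^o's formula the measure $u=\int_0^\infty\Prob(g_t\in\cdot)\dd t$ is a weak solution
of $(\frac12\sum_{k\ge1}\mathcal V_k^2-\mathcal V_0)u=0$ on the set where the
$e_0$-coordinate is positive. The fields $\mathcal V_0,\dots,\mathcal V_m$ and their
brackets span every tangent space. By H\"ormander's theorem \cite{Hor}, all weak solutions
of this equation are therefore smooth. Since $t\mapsto\Prob(g_t\in\cdot)$ is weakly
continuous, $\varphi(z)=u(e_0+z)$ is a density of $\mu$.

Let $B$ be a bounded open neighbourhood of $0$ on which the $e_0$-coordinate has modulus
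below $1/2$. The solutions in $L^1(B)$ form a closed subspace consisting of smooth
functions. By the closed graph theorem, $|\partial^\kappa v(0)|\le C_\kappa\|v\|_{L^1(B)}$
for each such solution $v$ and each multi-index $\kappa$. By left invariance this applies
to $v(x)=u(yx)$ with $y=e_0+z$, and
\[
\|v\|_{L^1(B)}=\int_{1/2}^{3/2}\Prob(g_t\in yB)\dd t .
\]
On the event $\{g_t\in yB\}$ we have $y\in g_tB^{-1}$, so $|z|\le C(1+|g_t|)^C$. Hence the
integral decays faster than any power of $|z|$. Finally, each derivative of $u$ at $y$ is
a linear combination of derivatives of $v$ at $0$ with coefficients polynomial in $z$.
\end{proof}

\begin{lem}\label{lem:approx}
For every integer $r\ge\max\{D,3\}$ there are an integer $C_*$ and functions $\varphi_n$,
$n\ge1$, with $\sup|\varphi_n-\varphi|\le C_*2^{-rn}$, such that $\varphi_n(z)$ can be
computed deterministically from $n$ and $z$ with at most $C_*n^22^{36Dn}$ operations.
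\end{lem}

\begin{proof}
For a law $\nu$ on $e_0+\mathfrak h$ let $\TT\nu$ be the law of $\delta_{1/\sqrt2}(xx')$,
where $x$ and $x'$ are independent with law $\nu$. Then $\TT\mu=\mu$, and $\TT^k\nu$ is
the law of $\delta_{2^{-k/2}}(x_1\cdots x_{2^k})$ with independent factors of law $\nu$.

\emph{Moments of products.} Let $x_1,x_2,\dots\in e_0+\mathfrak h$ be independent, with
centred coordinates of weight $1$. For a polynomial $F$ on $\mathfrak g$ that is
homogeneous of weight $w$,
\begin{equation}\label{mom}
|\E F(x_1\cdots x_k)|\le Ck^{w/2},
\end{equation}
where $C$ depends only on $F$ and on a bound for the moments of the $x_i$ up to weight $w$.
Indeed, $F(yx)-F(y)$ is a sum of terms $F_1(y)F_2(x)$, with $F_2$ a monomial of weight
$w'\ge1$ and $F_1$ homogeneous of weight $w-w'$. Take $y=x_1\cdots x_{i-1}$ and $x=x_i$
with $i\le k$. The terms with $w'=1$ have mean zero. By induction on $w$, the others have
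mean of modulus at most $Ck^{(w-2)/2}$. Summing over $i$ proves \eqref{mom}.

\emph{Discrete approximations.} Fix a large integer $w$, depending only on $r$ and
$\mathfrak g$. Let $\rho=2^{-9n}$. Divide $\R^D$ into cells, namely the cubes of side
$\rho$ that tile $[-1/\rho,1/\rho)^D$ and the complement of their union. The
\emph{reduction} of a finitely supported law is defined as follows. In every cell we
replace the measure by a nonnegative one on at most $N_w$ of its atoms, keeping the
integrals of all polynomials of weight at most $w$. Here $N_w$ is the dimension of this
polynomial space. As in Carath\'eodory's theorem, any $N_w+1$ atoms satisfy a linear
relation along which their masses can be shifted until one vanishes. So removing an atom
takes a bounded number of operations.

Let $\nu_0$ be the law of $e_0+\sum_{k=1}^m\pm e_k$ with independent fair signs, and let
$\nu_{j+1}$ be the reduction of $\TT\nu_j$. The moments of $\TT\nu$ up to weight $w$ are
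determined by those of $\nu$. So, up to weight $w$, the laws $\nu_j$ and $\TT\nu_{j-1}$
have the moments of $\TT^j\nu_0$. By \eqref{mom} these are bounded uniformly in $j$ and
$n$, and those of weight $1$ vanish.

\emph{The weak error.} Let $f$ be bounded by $1$ together with its derivatives up to order
$r$. Let $\nu,\nu'$ be any two of the laws $\mu$, $\nu_j$, $\TT\nu_j$. Exchanging the
factors one at a time gives
\begin{equation}\label{swap}
(\TT^k\nu-\TT^k\nu')f=\sum_{i=1}^{2^k}(\nu-\nu')f_i,\qquad
f_i(z)=\E f\big(y_i\,\delta_{2^{-k/2}}(e_0+z)\,y_i'\big),
\end{equation}
where $y_i$ and $y_i'$ are the rescaled products of the other factors. By \eqref{mom},
applied to even powers of the coordinates, $y_i$ and $y_i'$ have uniformly bounded
absolute moments of any prescribed order if $w$ is large enough. The group product is
polynomial, so $|f_i|\le1$ and
\begin{equation}\label{der}
|\partial^\kappa f_i(z)|\le C\,2^{-k\operatorname{weight}(\kappa)/2}(1+|z|)^{c}
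\qquad(|\kappa|\le r).
\end{equation}
The exponent $c$ and the order of the moments used here depend only on $r$ and
$\mathfrak g$. We choose $w$ large enough for these moments, for the absolute moments of
order $c+r$, and for all polynomials of degree below $r$.

Take first $(\nu,\nu')=(\nu_{j+1},\TT\nu_j)$. On each cube we may subtract from $f_i$ a
Taylor polynomial of degree $r-1$, which leaves at most $C\rho^r(1+|z|)^c$. The outer cell
has mass at most $C\rho^r$ by Markov's inequality. So \eqref{swap} is at most $C2^k\rho^r$
in modulus.

Next take $(\nu,\nu')=(\nu_0,\mu)$. These laws have the same moments up to weight $2$,
because the coordinates of weight $2$ on $\mathfrak h$ are L\'evy areas, which are centred.
Expand $f_i$ at $0$ to degree $2$. The terms of weight at most $2$ cancel. By \eqref{der},
the other terms and the remainder contribute at most $C2^{-3k/2}$. So \eqref{swap} is at
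most $C2^{-k/2}$ in modulus. The telescoping identity
\[
\nu_k-\mu=\sum_{j<k}\big(\TT^{k-j-1}\nu_{j+1}-\TT^{k-j-1}(\TT\nu_j)\big)
+\big(\TT^k\nu_0-\TT^k\mu\big)
\]
now gives $|(\nu_k-\mu)f|\le C(2^k\rho^r+2^{-k/2})$. For $k=6rn$ this is at most $C2^{-3rn}$.

\emph{Smoothing.} Let $\psi\in C^r(\R^D)$ be compactly supported and piecewise polynomial,
with integral $1$ and vanishing moments of degrees $1,\dots,r-1$. A product of univariate
functions $(1-x^2)_+^{r+1}$ times a suitable polynomial will do. Put
\[
\varphi_n(z)=\int2^{Dn}\psi\big(2^n(z-x)\big)\,\nu_{6rn}(\mathrm dx).
\]
The integrand and its derivatives up to order $r$ are bounded by $C2^{(D+r)n}\le C2^{2rn}$.
Replacing $\nu_{6rn}$ by $\mu$ therefore changes the integral by at most $C2^{-rn}$. By
Taylor's formula and Lemma~\ref{lem:schwartz}, the result differs from $\varphi(z)$ by at
most $C2^{-rn}$.

Each $\nu_j$ has $\Oo(\rho^{-2D})$ atoms, so $\TT\nu_j$ has $\Oo(2^{36Dn})$ atoms. The cell
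of an atom is found by $\Oo(n)$ comparisons, and there are $6rn$ reductions. This proves
the bound on the operations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Let $\phi_0(z)=\frac12\prod_{i=1}^D\frac32(1+|z_i|)^{-4}$, which has integral $1/2$. By
Lemma~\ref{lem:schwartz}, $\varphi\le\phi_0$ outside some cube. On this cube, by uniform
continuity, $\varphi$ is dominated by a step function $\phi_1$ with rational values on
finitely many dyadic cubes and with integral at most $3/2$. So $\phi=\phi_0+\phi_1$
satisfies $\varphi\le\phi$, $1\le\int\phi\le2$ and $\int\sqrt\phi<\infty$.

A point $(z,v)$ that is uniformly distributed under the graph of $\phi$ can be drawn with
$D+2$ uniform variables. One selects the component of the mixture, $D$ give the
coordinates of $z$ by inversion, and one gives $v$. We accept $z$ if $v\le\varphi(z)$ and
repeat otherwise. The accepted point has law $\mu$, and the expected number of trials is
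at most $2$. So at most $2(D+2)\le2|\mathcal A|$ random variables are used on average.

To decide whether $v\le\varphi(z)$, take $r=80D$ in Lemma~\ref{lem:approx} and compute
$\varphi_1(z),\varphi_2(z),\dots$ until $|v-\varphi_n(z)|>C_*2^{-rn}$. Then
$v-\varphi_n(z)$ has the sign of $v-\varphi(z)$. Stage $n+1$ is reached only if
$|v-\varphi(z)|\le2C_*2^{-rn}$, which has probability at most
\[
\int\min\{\phi,4C_*2^{-rn}\}\le C2^{-rn/2}\int\sqrt\phi\le C2^{-40Dn}.
\]
The expected number of operations in a trial is thus at most
$C\sum_{n\ge0}(n+1)^22^{-4Dn}<\infty$. Wald's identity completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}\label{sec:pupper}

Given $Y_n$, a step of \eqref{two} depends on the noise only through $\Delta W_n$ and
$BI_n$, where $B=b(t_n,Y_n)$. Let $m'=\min\{d,m\}$. Compute an orthogonal $m\times m$
matrix $\Theta$ such that $B\Theta=(B_1,0)$ with $B_1\in\R^{d\times m'}$. Then
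$\widetilde W_u=h_n^{-1/2}\Theta^T(W_{t_n+uh_n}-W_{t_n})$ is a Wiener process independent
of $\mathcal F_{t_n}$. If $V$ denotes its first $m'$ coordinates, then
\[
\Delta W_n=\sqrt{h_n}\,\Theta\widetilde W_1,\qquad
BI_n=h_nB_1\Big(\int_0^1V\dd\widetilde W^T\Big)\Theta^T .
\]
Apply Theorem~\ref{thm:all} to $V$ with $\ell=2$ and $\ell_0=1$, so that
$|\mathcal A|=4m'^2+3m'+2\le9m'^2$. This gives $V_1$ and $\int_0^1V\dd V^T$, together with
$\int_0^1V^i\dd u=J_{(i,0)}$ and $\int_0^1V^iV^j\dd u=J_{(i,j,0)}+J_{(j,i,0)}$. Given $V$,
the vectors $(\widetilde W_1^k,\int_0^1V\dd\widetilde W^k)$ for $k>m'$ are independent and
centred Gaussian. Their covariance matrix is $\int_0^1(1,V^T)^T(1,V^T)\dd u$, which is now
known. So each of them takes $m'+1$ Gaussian variables.

In total, at most $18m'^2+2m'(m-m')\le18dm$ random variables are used on average, and the
step takes $d+2dm\le3dm$ function values. The expected number of operations is bounded in
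terms of $d$ and $m$. By Theorem~\ref{thm:conv}\,ii), an equidistant grid with
$\lceil C/\varepsilon\rceil$ steps gives error at most $\varepsilon$. The last assertion
follows from Theorem~\ref{thm:area}, since the product $BI_n$ takes $\Oo(dm^2)$
operations.\qed

\subsection{Proof of Theorem~\ref{thm:lower}}\label{sec:plower}

Fix a smooth function $\psi\ne0$ supported in $(0,1)^3$ with $|\psi|\le1$. Let
$M=(d-3)m\ge dm/4$ and $0<\delta\le1$, and write $\bar x=(x_1,x_2,x_3)$. Put $a=0$. For
$i\le3$ let $b^{i,k}=1$ if $k=i$ and $b^{i,k}=0$ otherwise. For $i\ge4$ let
\[
b^{i,k}(x)=\frac{c_0\delta^2}{\sqrt M}\sum_{z\in\mathbb Z^3}\varsigma_{i,k,z}\,
\psi(\bar x/\delta-z),\qquad \varsigma_{i,k,z}\in\{-1,1\}.
\]
For a small absolute constant $c_0>0$, all these SDEs belong to $\mathcal K_{d,m}$. We
have $\bar X=\bar W$ and, for $i\ge4$,
\[
X_1^i=\frac{c_0\delta^2}{\sqrt M}\sum_{k,z}\varsigma_{i,k,z}\,\xi_{k,z},\qquad
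\xi_{k,z}=\int_0^1\psi(\bar W_t/\delta-z)\dd W_t^k .
\]
Almost surely only finitely many $\xi_{k,z}$ are nonzero. We claim that, with absolute
constants $c_1,c_2>0$ and for every $k$,
\begin{equation}\label{xi}
\E\sum_z\xi_{k,z}^2\ge c_1,\qquad \E\sum_z\xi_{k,z}^4\le c_2\delta^2 .
\end{equation}
For $t\ge1/2$ the law of $\bar W_t/\delta$ modulo $\mathbb Z^3$ has a density bounded below
by an absolute constant. This and the It\^o isometry give the first bound. For the second,
let $T_z$ be the time that $\bar W$ spends in $\delta(z+[0,1)^3)$ up to time $1$.
Burkholder's inequality gives $\E\xi_{k,z}^4\le C\,\E T_z^2$, and
\[
\E\sum_zT_z^2\le\int_0^1\!\!\int_0^1\Prob\big(|\bar W_t-\bar W_u|\le\sqrt3\,\delta\big)\dd u\dd t
\le C\int_0^\infty\min\{1,\delta^3u^{-3/2}\}\dd u=3C\delta^2 .
\]

Now let the signs be independent and fair, and independent of $W$ and of the random
numbers of the method. Suppose that the method makes at most $n$ evaluations on average
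for each SDE in the class. An evaluation depends on at most one sign, and we reveal that
sign to the method. Let $\mathcal R$ be the set of revealed indices $(i,k,z)$, so that
$\E|\mathcal R|\le n$. Given $W$, the random numbers and the revealed signs, the other
signs are still independent and fair. The mean square error is at least the mean
conditional variance of $X_1$. Hence
\[
\varepsilon^2\ge\frac{c_0^2\delta^4}{M}\,\E\sum_{(i,k,z)\notin\mathcal R}\xi_{k,z}^2 .
\]
By the Cauchy-Schwarz inequality and \eqref{xi},
\[
\E\sum_{(i,k,z)\in\mathcal R}\xi_{k,z}^2
\le\Big(\E|\mathcal R|\cdot\E\sum_{i,k,z}\xi_{k,z}^4\Big)^{1/2}\le(nMc_2\delta^2)^{1/2}.
\]
Therefore $\varepsilon^2\ge c_0^2\delta^4\big(c_1-(nc_2\delta^2/M)^{1/2}\big)$. Put
$\varepsilon_0=c_0\sqrt{c_1}/2$ and $\delta^2=\varepsilon/\varepsilon_0$. Then
$c_0^2\delta^4=4\varepsilon^2/c_1$, so $(nc_2\delta^2/M)^{1/2}\ge3c_1/4$. This gives
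\[
n\ge\frac{9c_1^2\varepsilon_0}{16c_2}\cdot\frac M\varepsilon
\ge\frac{9c_1^2\varepsilon_0}{64c_2}\cdot\frac{dm}\varepsilon ,
\]
which proves the theorem.\qed

\end{document}
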